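\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{Linear-Size Sparsifiers for the Interchange Process}
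\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the sparsification of \emph{weighted sums of transpositions}. A weighted graph on $n$ vertices defines an element $\cL_w=\sum_e w_e(1-\tau_e)$ of the group algebra of $S_n$, where $\tau_e$ exchanges the endpoints of $e$. Depending on the representation in which it acts, $\cL_w$ is the graph Laplacian, the Quantum Max-Cut Hamiltonian, a Heisenberg Hamiltonian of larger local dimension, or the Laplacian of the interchange process. Batson, Spielman and Srivastava showed that the first of these has sparsifiers of linear size. For the second, Basu, Brakensiek, Kothari and Putterman recently obtained size $n\cdot\mathrm{polylog}(n)/\eps^2$.

We prove that every weighted graph has a reweighted subgraph with $O(n/\eps^{40})$ edges which preserves $\cL_w$ to within a factor of $1\pm\eps$ in \emph{all representations of $S_n$ at once}. For fixed $\eps$ this size is optimal. The main step is to show that a randomly signed sum of $m\gg n$ distinct transpositions has operator norm $o(m)$. Matrix concentration and de Finetti theorems do not give this, because their errors grow with the dimension. We use the long rows and columns of Young diagrams to reduce the question to Grothendieck's inequality.
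\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a graph with $n$ vertices and nonnegative edge weights. The \emph{interchange process} on $G$ puts a distinct card on each vertex and exchanges the two cards on an edge $e$ at rate $w_e$. In this work we determine, for every fixed accuracy, the order of the number of edges needed to approximate its Dirichlet form.

\subsection{Background}

Write $\tau_{uv}$ for the transposition of $u$ and $v$ in the symmetric group $S_V$, and put
\[
\cL_w=\sum_{e\in E}w_e(1-\tau_e)\in\C[S_V].
\]
For self-adjoint $a,b\in\C[S_V]$, we write $a\preceq b$ if $b-a$ is positive semidefinite in every unitary representation. It is equivalent to require this in the regular representation, where $-\cL_w$ generates the interchange process.

\begin{definition}
A \emph{$(1\pm\eps)$ interchange sparsifier} of $G$ is a weight function $w':E\to\R_{\ge0}$ with
\[
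(1-\eps)\cL_w\preceq\cL_{w'}\preceq(1+\eps)\cL_w .
\]
Its \emph{size} is the number of edges with $w'_e>0$.
\end{definition}

\paragraph{From Spectral Sparsifiers to Quantum Cuts.}
On $\C^V$, the element $\cL_w$ acts as the graph Laplacian. Batson, Spielman and Srivastava~\cite{BSS} proved that $O(n/\eps^2)$ edges suffice in this representation. For $\eps\ge n^{-1/2}$, that many are needed even to preserve cuts~\cite{AKW}.

On $(\C^2)^{\otimes V}$, it acts as the Quantum Max-Cut Hamiltonian, which is the direct sum of the Laplacians of all Kikuchi graphs of $G$. Answering a question from~\cite{BBP}, Basu, Brakensiek, Kothari and Putterman~\cite{BBKP} proved that $n\cdot\mathrm{polylog}(n)/\eps^2$ edges suffice there. This is the closest earlier work. It uses expander decomposition, independent sampling, and the inequality of Alon and Kozma~\cite{AK}, which rests on the octopus inequality~\cite{CLR}. It asks for the smallest possible size of such a sparsifier, and leaves a polylogarithmic gap to the lower bound.

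\paragraph{Cayley Graphs.}
An interchange sparsifier is the same as a Cayley sparsifier of the Cayley graph of $S_V$ generated by the weighted transpositions. Cayley graphs of a finite group $\Gamma$ have sparsifiers with $\mathrm{polylog}|\Gamma|/\eps^2$ generators~\cite{HLMPZ,BKLM}, but for transpositions those bounds exceed the trivial bound $\binom n2$. For abelian groups, $O(\log|\Gamma|/\eps^2)$ generators suffice~\cite{BKMT}. Even a bound of that form would give only $O(n\log n)$ for $S_n$.

\paragraph{Barriers to Linear Size.}
Independent sampling cannot reach linear size, since it leaves isolated vertices in the complete graph. The potential function of~\cite{BSS} charges for the dimension, and irreducible representations of $S_n$ can have dimension $e^{\Omega(n\log n)}$. One might hope to replace quantum states by product states, for which the problem is a Euclidean one. However, the approximation theorem of Brand\~ao and Harrow~\cite{BH} on $D$-regular graphs has error $O((d^2\log d/D)^{1/3})$ per edge in local dimension $d$. To see every representation of $S_n$ we need $d=n$, while we want $D$ to be constant. This leads to the following question.
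\begin{center}
\emph{Does a linear number of edges suffice in all representations at once?}
\end{center}

\subsection{Our Contributions}

\subsubsection{Sparsifiers of Linear Size}

Our main theorem answers this question affirmatively.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$, every weighted graph on $n$ vertices has a $(1\pm\eps)$ interchange sparsifier of size $O(n/\eps^{40})$.
\end{theorem}

A sparsifier of a connected graph must be connected, so the dependence on $n$ is optimal. For fixed $\eps$, the theorem removes all logarithmic factors from the bound of~\cite{BBKP}, and it does so for every local dimension.

Two things remain open. We do not obtain the dependence $\eps^{-2}$, so for qubits the bound of~\cite{BBKP} is still the better one when $\eps$ is below a suitable negative power of $\log n$. Also, our proof shows existence and does not give a polynomial-time algorithm.

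\subsubsection{Randomly Signed Transpositions}

Theorem~\ref{thm:main} is deduced from the following estimate, in which $\|\cdot\|$ is the largest operator norm over all unitary representations.

\begin{theorem}\label{thm:signs}
Let $(V,E)$ be a simple graph with $n$ vertices and $m$ edges, and let $(\sigma_e)_{e\in E}$ be independent uniform signs. For every $\eta\in(0,1)$,
\[
\E\Big\|\sum_{e\in E}\sigma_e\tau_e\Big\|\le\eta m+O(n/\eta^{36}).
\]
\end{theorem}

For comparison, the noncommutative Khintchine inequality gives $O(\sqrt{m\,n\log n})$, which is trivial unless $m\gg n\log n$.

\subsubsection{Applications to Spin Systems and Markov Chains}

Each of the following statements comes from evaluating Theorem~\ref{thm:main} in a representation and, for eigenvalues, applying the Courant--Fischer theorem.

\begin{corollary}
Every weighted graph on $n$ vertices has one reweighted subgraph with $O(n/\eps^{40})$ edges that preserves all of the following to within a factor of $1\pm\eps$:
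\begin{enumerate}
\item the energy of every state under the Quantum Max-$d$-Cut Hamiltonian $\sum_e w_e(I-\mathrm{SWAP}_e)$ on $(\C^d)^{\otimes V}$, for every $d\ge2$;
\item the Dirichlet form of the interchange process, and hence all of its eigenvalues and its log-Sobolev constant;
\item the Dirichlet form of the exclusion process, for any number of particles and species.
\end{enumerate}
\end{corollary}

\subsection{Technical Overview}

\paragraph{Symmetric Clusters.}
If $\psi=\bigotimes_v z_v$ is a product state, then $\langle\psi,\tau_{uv}\psi\rangle=|\langle z_u,z_v\rangle|^2$ is a Gram matrix of unit vectors. Grothendieck's inequality then bounds any signed sum of these numbers by a cut norm. Section~\ref{sec:sym} recovers such a Gram matrix for states that are symmetric on large disjoint clusters, along the edges of any graph whose degree is much smaller than the cluster size. We split each cluster coherently into channels and measure most of the channels. The remaining channel then supplies a positive semidefinite matrix.

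Splitting a mode in order to measure noncommuting observables is the idea behind heterodyne detection in quantum optics, and conditioning on a partial measurement is also central to~\cite{BH}. The feature we need is that the error here does not depend on the local dimension.

\paragraph{Arbitrary Clusters.}
An arbitrary state has no such symmetry. But if an operator commutes with all permutations of a set $A$, we may choose its extremal eigenvector so that the long rows of the Young diagram of $A$ become symmetric clusters and the long columns become antisymmetric ones. The rest of the diagram contributes little (Section~\ref{sec:arb}). This is a finite form of the Thoma--Vershik--Kerov picture~\cite{VK}, in which only long rows and columns survive in the limit.

\paragraph{Creating Clusters.}
In Section~\ref{sec:signs} we split the graph into stars. Cauchy--Schwarz removes the center of each star and leaves a sum of $3$-cycles on its leaves. Random sampling then turns some leaves into disjoint clusters, to which the preceding step applies.

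\paragraph{From Signs to Sparsifiers.}
The vectors of edge energies form a real-valued code in the sense of Khanna, Putterman and Sudan~\cite{KPS}. As in their work, we bound covers of this code after grouping its entries by magnitude. Their general theorem loses polylogarithmic factors, so we finish with the volume and partial coloring method of Reis and Rothvoss~\cite{RR}. That method only needs a cover of size $e^{O(m)}$, which lets us record the rough magnitude of every entry. We then contract stars between well-separated scales, as in constructions of weighted spanners~\cite{MPVX}, so that the total number of vertices over all scales has no factor of $\log n$ (Section~\ref{sec:build}).

\section{Preliminaries}

The letters $C$ and $c$ denote positive absolute constants, which may change between occurrences.

\subsection{States}

A \emph{state} is a unit vector $\psi$ in a finite-dimensional unitary representation of $S_V$. We write $\ex a=\langle\psi,a\psi\rangle$. For self-adjoint $a$, the norm $\|a\|$ is the maximum of $|\ex a|$ over all states. It does not change if $a$ is viewed in a larger symmetric group. We set $\tau_{uu}=1$. For distinct $x,y,z$,
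\begin{equation}\label{eq:conj}
\tau_{yx}\tau_{yz}=\tau_{yz}\tau_{xz}=\tau_{xz}\tau_{yx}.
\end{equation}
The \emph{sign twist} of a state is the same vector in the tensor product with the sign representation. It replaces each $\tau_{uv}$ by $-\tau_{uv}$.

An \emph{energy profile} is a function $\delta_{uv}=\lambda(1-\ex{\tau_{uv}})$ on pairs of vertices, for some state and some $\lambda\ge0$.

\begin{claim}\label{clm:profiles}
Energy profiles form a convex cone. If $\delta$ is an energy profile, then:
\begin{enumerate}
\item $|\sqrt{\delta_{uz}}-\sqrt{\delta_{vz}}|\le2\sqrt{\delta_{uv}}$ for all $u,v,z$;
\item there is a state with $\ex{\tau_{uv}}=\exp(-\delta_{uv})$ for all $u,v$.
\end{enumerate}
\end{claim}

\begin{proof}
Convexity follows by taking direct sums. The function $\pi\mapsto\|\pi\psi-\psi\|$ is subadditive, and its square at $\tau_{uv}$ is $2(1-\ex{\tau_{uv}})$. For distinct $u,v,z$ we have $\tau_{uz}=\tau_{uv}\tau_{vz}\tau_{uv}$, which gives the first item; the other cases are trivial. The function $\phi(\pi)=\ex\pi$ is positive definite. By the Schur product theorem, so is $e^{-\lambda}\sum_j\lambda^j\phi^j/j!$. Every positive definite function on a finite group with value $1$ at the identity comes from a state, which gives the second item.
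\end{proof}

\subsection{Young Diagrams}

Let $S^\lambda$ be the irreducible representation with diagram $\lambda$. The \emph{content} of the box in row $i$ and column $j$ is $j-i$, and $c(\lambda)$ is the sum of the contents of $\lambda$. For $y\notin A$, put
\[
J_{y,A}=\sum_{a\in A}\tau_{ya}.
\]
This element commutes with $S_A$. We use two standard facts; see~\cite{CST}.

\begin{fact}\label{fact:content}
The sum of all transpositions of $S_A$ acts on $S^\lambda$ as the scalar $c(\lambda)$. On the $\lambda$-isotypic component of $S_A$, every eigenvalue of $J_{y,A}$ is the content of a box that can be added to $\lambda$.
\end{fact}

\begin{fact}[Special case of Pieri's rule]\label{fact:pieri}
Let $\bar\lambda$ be obtained from $\lambda$ by deleting its first row, and let $A=B\sqcup R$, where $|A|=|\lambda|$ and $|R|=|\bar\lambda|$. The restriction of $S^\lambda$ to $S_B\times S_R$ contains $\mathrm{triv}\otimes S^{\bar\lambda}$. The same holds for the first column, with $\mathrm{sgn}$ in place of $\mathrm{triv}$.
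\end{fact}

\subsection{Tools from Convex Geometry}

For a real matrix $\sigma$, let $\|\sigma\|_{\infty\to1}$ be the maximum of $\sum_{g,y}\sigma_{gy}\alpha_g\beta_y$ over sign vectors $\alpha,\beta$. Grothendieck's inequality~\cite{Pis} states that, for vectors $\zeta_g$ in a real Hilbert space,
\begin{equation}\label{eq:groth}
\sum_y\Big\|\sum_g\sigma_{gy}\zeta_g\Big\|\le2\,\|\sigma\|_{\infty\to1}\max_g\|\zeta_g\|.
\end{equation}

\begin{theorem}[{\cite[Theorem 7]{RR}}]\label{thm:partial}
For every $\beta>0$ there is $s_\beta>0$ with the following property. If $Q\subseteq[-1,1]^m$ is a symmetric convex body with $\vol(Q)\ge\beta^m$, then some $x\in s_\beta Q\cap[-1,1]^m$ has $|x_j|=1$ for at least $m/2$ indices $j$.
\end{theorem}

The Blaschke--Santal\'o and Bourgain--Milman~\cite{BM} inequalities say that every symmetric convex body $W\subseteq\R^m$ satisfies
\[
c^m/m!\le\vol(W)\,\vol(W^\circ)\le C^m/m!.
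\]
They let us pass between volumes and covers. Let $B_1$ be the unit ball of $\ell_1^m$, whose volume is $2^m/m!$.

\begin{lemma}\label{lem:dual}
For a nonempty bounded set $\cY\subseteq\R^m$ and $r>0$, let
\[
Q(\cY,r)=\{x\in[-1,1]^m:\ |\langle x,y\rangle|\le r\text{ for all }y\in\cY\}.
\]
\begin{enumerate}
\item If $\vol\,Q(\cY,r)\ge1$, then $\cY$ is covered by $C^m$ translates of $rB_1$.
\item If $\cY$ is convex, contains $0$, and is covered by $A^m$ translates of $rB_1$, then $\vol\,Q(\cY,r)\ge(c/A^2)^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ be the closed convex hull of $B_1\cup(\cY/r)\cup(-\cY/r)$, so that $W^\circ=Q(\cY,r)$. In the first case, $\vol(W)\le C^m\vol(B_1)$. The balls of radius $1/2$ around a maximal $1$-separated subset of $W$ have disjoint interiors and lie in $\frac32W$. So this subset has at most $(3C)^m$ points. In the second case, $W$ lies in the closure of $B_1+(\cY-\cY)/r$, which is covered by $A^{2m}$ translates of $3B_1$. Hence $\vol(W)\le(6A^2)^m/m!$, and we apply the Bourgain--Milman inequality.
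\end{proof}

\section{Warming Up: States That Are Symmetric on Large Clusters}\label{sec:sym}

Throughout this section, $\kappa$ is a positive integer and $\cB$ is a family of pairwise disjoint subsets of $V$, called \emph{clusters}, each of size at least $\kappa$. The state $\psi$ is fixed by $S_B$ for every $B\in\cB$. For $b\in B$, $b'\in B'$ and $y$ outside all clusters, define
\[
K(B,B')=\ex{\tau_{bb'}},\qquad K(y,B)=\ex{\tau_{yb}}.
\]
These numbers do not depend on $b$ or $b'$, and $K(B,B)=1$. They are unchanged if we shrink the clusters, so in both proofs below we assume that every cluster has exactly $\kappa$ elements. We prove two lemmas.

\begin{lemma}\label{lem:gram}
Let $H$ be a graph on $\cB$ of maximum degree at most $R$. There are vectors $(\zeta_B)_{B\in\cB}$ in a real Hilbert space such that
\[
|\langle\zeta_B,\zeta_{B'}\rangle-K(B,B')|\le\frac{2R+3}{\kappa}
\]
whenever $B=B'$ or $\{B,B'\}$ is an edge of $H$.
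\end{lemma}

\begin{lemma}\label{lem:probe}
For distinct clusters $B_1,\dots,B_q$, a vertex $y$ outside them, and real numbers $c_1,\dots,c_q$,
\[
\Big(\sum_i c_iK(y,B_i)\Big)^2\le\sum_{i,j}c_ic_jK(B_i,B_j)+\frac{2(q+1)}{\kappa}\sum_ic_i^2 .
\]
\end{lemma}

\subsection{Splitting Clusters into Channels}

Let $t=2R+3$. Let $\mathcal F$ be the Hilbert space with orthonormal basis $\ket{B,j}$, for $B\in\cB$ and $0\le j<t$. We call $j$ the \emph{channel}. Put $\ket B=t^{-1/2}\sum_j\ket{B,j}$, and let $P$ be the orthogonal projection onto the span of these orthonormal vectors.

Let $U$ be the union of the clusters, and let $S_U$ act on $\mathcal F^{\otimes U}$ by permuting factors. Let $\Lambda\in\mathcal F^{\otimes U}$ be the product vector whose factor at each $x\in B$ is $\ket B$. Both $\Lambda$ and $\psi$ are fixed by $\Sigma=\prod_BS_B$, and the vectors $\pi\Lambda$ for $\pi\in S_U/\Sigma$ are orthonormal. Thus
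\[
\Psi=[S_U:\Sigma]^{-1/2}\sum_{\pi\in S_U/\Sigma}\pi\psi\otimes\pi\Lambda
\]
is a unit vector. For an operator $f$ on $\mathcal F$, let $f_x$ be $f$ acting on the factor $x$, and let $\hat f=\sum_{x\in U}f_x$. If $f$ is positive semidefinite, so is $\hat f$. If $f$ and $f'$ commute, so do $\hat f$ and $\hat f'$.

\begin{claim}\label{clm:moments}
For every $f$ we have $\langle\Psi,\hat f\Psi\rangle=\kappa\sum_B\bra Bf\ket B$ and
\[
\|\hat f\Psi\|^2=\kappa\sum_B\big\|f\ket B\big\|^2+\Phi(PfP),
\]
where $\Phi$ is a function with $\Phi(0)=0$ and
\[
\Phi\big(\kappa^{-1}\ket B\bra{B'}\big)=\begin{cases}K(B,B')&\text{if }B\ne B',\\ 1-1/\kappa&\text{if }B=B'.\end{cases}
\]
\end{claim}

\begin{proof}
If an operator $T$ on $\mathcal F^{\otimes U}$ commutes with $S_U$, then expanding $\Psi$ gives
\begin{equation}\label{eq:expand}
\langle\Psi,T\Psi\rangle=\sum_{\pi\in S_U/\Sigma}\langle\pi\psi,\psi\rangle\,\langle\pi\Lambda,T\Lambda\rangle .
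\end{equation}
When $\pi\notin\Sigma$, the vectors $\pi\Lambda$ and $\Lambda$ are orthogonal in at least two factors. So for $T=\hat f$ only the trivial coset contributes, which proves the first formula.

Next, $\hat f^*\hat f=\widehat{f^*f}+\sum_{x\ne x'}f^*_xf_{x'}$. Define $\Phi(f)$ to be the expectation of the last sum in $\Psi$. Every $P_x$ fixes $\Psi$, so $\Phi(f)=\Phi(PfP)$. Now take $f=\kappa^{-1}\ket B\bra{B'}$. If $B\ne B'$, the sum maps $\Lambda$ to $\kappa^{-2}\sum_{x\in B,\,x'\in B'}\tau_{xx'}\Lambda$. If $B=B'$, it maps $\Lambda$ to $\kappa^{-2}\kappa(\kappa-1)\Lambda$. Apply~\eqref{eq:expand}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gram}]
Define $z^j_{BB'}=(t/\kappa)\ket{B,j}\bra{B',j}$. Then $Pz^j_{BB'}P=\kappa^{-1}\ket B\bra{B'}$ for every $j$. Write $Z_{BB'}=\widehat{z^0_{BB'}}$. By Claim~\ref{clm:moments},
\begin{equation}\label{eq:Z}
\|Z_{BB'}\Psi\|^2=K(B,B')+\frac t\kappa\quad(B\neq B'),\qquad
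\|Z_{BB}\Psi\|^2\le1+\frac t\kappa,\qquad
\langle\Psi,Z_{BB}\Psi\rangle=1.
\end{equation}

By Vizing's theorem, $H$ has a proper edge coloring with colors $1,\dots,R+1$. Orient its edges arbitrarily. For an edge $e=(B,B')$ of color $l$, define the self-adjoint operators
\[
x_e=\frac{z^{2l-1}_{BB'}+z^{2l-1}_{B'B}}{2},\qquad y_e=\frac{z^{2l}_{BB'}-z^{2l}_{B'B}}{2\mathrm i}.
\]
These operators are supported on mutually orthogonal subspaces, all orthogonal to channel $0$. So the operators $\hat x_e,\hat y_e$ commute with one another and with every $Z_{B''B'''}$. Let $\Pi_\omega$ be their joint spectral projections. Put $p_\omega=\|\Pi_\omega\Psi\|^2$, and ignore outcomes with $p_\omega=0$. Define
\[
G^\omega_{BB'}=\frac{\langle\Pi_\omega\Psi,Z_{BB'}\Pi_\omega\Psi\rangle}{p_\omega},\qquad
\Gamma_{BB'}=\sum_\omega p_\omega|G^\omega_{BB'}|^2 .
\]
For all complex numbers $v_B$, the operator $\sum_{B,B'}\overline{v_B}v_{B'}z^0_{BB'}$ is positive semidefinite. Hence each matrix $G^\omega$ is positive semidefinite. By the Schur product theorem, $\Gamma$ is a real positive semidefinite matrix. Let $(\zeta_B)$ be vectors with Gram matrix $\Gamma$.

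Since $Z_{BB'}$ commutes with each $\Pi_\omega$, the number $\Gamma_{BB'}$ is the squared length of the projection of $Z_{BB'}\Psi$ onto $\mathcal W=\mathrm{span}\{\Pi_\omega\Psi\}$. As $\Psi\in\mathcal W$, equation~\eqref{eq:Z} gives $1\le\Gamma_{BB}\le1+t/\kappa$.

For an edge $e=(B,B')$, the vector $(\hat x_e+\mathrm i\hat y_e)\Psi$ lies in $\mathcal W$. The operator $f=z^0_{BB'}-x_e-\mathrm iy_e$ satisfies $PfP=0$, and its three terms have orthogonal ranges. By Claim~\ref{clm:moments},
\[
\|\hat f\Psi\|^2=\frac t\kappa+\frac t{2\kappa}+\frac t{2\kappa}=\frac{2t}\kappa .
\]
So the squared distance from $Z_{BB'}\Psi$ to $\mathcal W$ is at most $2t/\kappa$. Together with~\eqref{eq:Z}, this gives $|\Gamma_{BB'}-K(B,B')|\le t/\kappa$.
\end{proof}

\subsection{Removing a Single Vertex}

\begin{proof}[Proof of Lemma~\ref{lem:probe}]
Let $U=\{y\}\cup\bigcup_iB_i$ and $d=q+1$. Set $a_b=c_i/\kappa$ for $b\in B_i$, and let $X=\sum_ba_b\tau_{yb}$. We claim that on $(\C^d)^{\otimes U}$,
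\begin{equation}\label{eq:probe}
X^2\preceq\sum_{b,b'}a_ba_{b'}\tau_{bb'}+2d\sum_ba_b^2 .
\end{equation}
Add one more factor $\C^d$, indexed by $0$, and let $X_0=\sum_ba_b\tau_{0b}$. The partial trace $\Tr_0[X_0(1-\tau_{0y})X_0]$ is positive semidefinite. We have $\Tr_0\,1=d$ and $\Tr_0\,\tau_{0b}=1$. Using~\eqref{eq:conj}, for $b\ne b'$,
\[
\Tr_0(\tau_{0b}\tau_{0b'})=\tau_{bb'},\qquad
\Tr_0(\tau_{0b}\tau_{0y}\tau_{0b'})=\tau_{yb'}\tau_{yb},\qquad
\Tr_0(\tau_{0b}\tau_{0y}\tau_{0b})=d\,\tau_{yb}.
\]
Therefore
\[
0\preceq\sum_{b\ne b'}a_ba_{b'}\tau_{bb'}-\Big(X^2-\sum_ba_b^2\Big)+d\sum_ba_b^2(1-\tau_{yb}),
\]
which implies~\eqref{eq:probe}.

The span of $S_U\psi$ is a quotient of the permutation representation on $S_U/\prod_iS_{B_i}$. That representation occurs in $(\C^d)^{\otimes U}$, as the span of the orbit of the basis vector with label $i$ on $B_i$ and label $d$ on $y$. By complete reducibility, \eqref{eq:probe} also holds on the span of $S_U\psi$. Take its expectation in $\psi$ and use $\ex X^2\le\ex{X^2}$.
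\end{proof}

\section{Clusters in an Arbitrary State}\label{sec:arb}

In this section and the next, we fix an integer $h\ge2$ and set
\[
\Delta=h^4,\qquad\kappa=h^{13},\qquad k=h^{14},\qquad s=2\Delta k=2h^{18}.
\]
The goal of this section is the following lemma, which assumes no symmetry.

\begin{lemma}\label{lem:key}
Let $(A_g)_{g\in\cG}$ be pairwise disjoint subsets of $V$, each of size at most $2k$, and let $Y\subseteq V$ be disjoint from all of them. Let $F\subseteq\cG\times Y$ be a bipartite graph of maximum degree at most $2\Delta$. Let $\sigma$ be a matrix with entries $\pm1$ on $F$ and $0$ elsewhere. Then
\[
\frac1{k^2}\Big\|\sum_{(g,y)\in F}\sigma_{gy}J_{y,A_g}^2\Big\|\le C\big(\|\sigma\|_{\infty\to1}+h^{-2}|F|\big).
\]
\end{lemma}

\subsection{Peeling Long Rows and Columns}

Consider a copy of $S^\lambda$ for the group $S_A$. Start with $R_0=A$ and $\lambda^0=\lambda$. As long as $\lambda^{i-1}$ has a first row or first column with at least $\kappa$ boxes, delete one such row or column to obtain $\lambda^i$. Choose $R_i\subset R_{i-1}$ with $|R_i|=|\lambda^i|$, and put $B_i=R_{i-1}\setminus R_i$. Set $\theta(B_i)=1$ for a row and $\theta(B_i)=-1$ for a column. The process stops after $l\le|A|/\kappa$ steps.

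By repeated use of Fact~\ref{fact:pieri}, the copy of $S^\lambda$ contains a unit vector $\psi$ such that:
\begin{enumerate}
\item $\psi$ lies in the $\lambda^i$-isotypic component of $S_{R_i}$, for $0\le i\le l$;
\item $\tau\psi=\theta(B_i)\psi$ for every transposition $\tau\in S_{B_i}$, for $1\le i\le l$.
\end{enumerate}
We call a state with these two properties \emph{adapted to $A$}, with clusters $B_1,\dots,B_l$. For $y\notin A$, the number $K(y,B_i)=\ex{\tau_{yb}}$ again does not depend on $b\in B_i$.

\begin{claim}\label{clm:peel}
If $\psi$ is adapted to $A$ and $y\notin A$, then
\[
\Big|\ex{J_{y,A}^2}-\sum_{i=1}^l|B_i|^2\,\theta(B_i)K(y,B_i)\Big|\le\kappa^2+\frac{2|A|^2}\kappa .
\]
\end{claim}

\begin{proof}
Fix $i$, and write $B=B_i$, $R=R_i$ and $b=|B|$. Suppose first that a row was deleted. All other boxes move up by one row, so $c(\lambda^{i-1})=\binom b2+c(\lambda^i)-|R|$. By Fact~\ref{fact:content},
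\[
\sum_{a\in R}J_{a,B}\psi=-|R|\psi .
\]
Since $\psi$ is fixed by $S_B$, we have $(1+J_{a,B})\psi=(b+1)\Pi_a\psi$, where $\Pi_a$ is the orthogonal projection onto the vectors fixed by $S_{B\cup\{a\}}$. It follows that $\sum_{a\in R}\|\Pi_a\psi\|^2=0$. Hence $J_{a,B}\psi=-\psi$ for every $a\in R$.

By~\eqref{eq:conj}, $J_{y,B}\tau_{ya}=\tau_{ya}J_{a,B}$ for $a\in R$. Also by~\eqref{eq:conj}, $\tau_{yx}\tau_{yz}\psi=\tau_{yz}\psi$ for distinct $x,z\in B$. These identities give
\[
J_{y,B}J_{y,R}\psi=-J_{y,R}\psi,\qquad J_{y,B}^2\psi=b\psi+(b-1)J_{y,B}\psi .
\]
Expanding $J_{y,R_{i-1}}^2=(J_{y,B}+J_{y,R})^2$, we obtain
\[
\big|\ex{J_{y,R_{i-1}}^2}-\ex{J_{y,R_i}^2}-b^2\theta(B)K(y,B)\big|
=\big|b(1-K(y,B))-2\ex{J_{y,R}}\big|\le2|A| .
\]
If a column was deleted, the same bound follows by passing to the sign twist. This transposes all diagrams, negates $K(y,B)$, and leaves each $J^2$ unchanged.

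Finally, every row and column of $\lambda^l$ is shorter than $\kappa$. So $0\le\ex{J_{y,R_l}^2}\le\kappa^2$ by Fact~\ref{fact:content}. Summing over $i$ proves the claim.
\end{proof}

\subsection{Concluding the Lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
The operator in the statement is self-adjoint and commutes with $\prod_gS_{A_g}$. In the regular representation, take an eigenspace whose eigenvalue has the largest absolute value. It contains an irreducible representation $\bigotimes_gS^{\lambda_g}$ of this product group. So the norm is attained by a state $\psi$ that is adapted to every $A_g$ at once.

Let $\cB_g$ be the set of clusters of $A_g$, and put $\alpha_B=|B|^2/k^2$. Then $|\cB_g|\le2h$ and $\sum_{B\in\cB_g}\alpha_B\le4$. By Claim~\ref{clm:peel}, the left side of the lemma is within $O(h^{-2}|F|)$ of the absolute value of
\[
\sum_{(g,y)\in F}\sigma_{gy}\sum_{B\in\cB_g}\alpha_B\,\theta(B)K(y,B).
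\]
We bound the contribution of the clusters with $\theta(B)=1$. The other clusters are handled by the same argument in the sign twist of $\psi$. So discard them from each $\cB_g$; Section~\ref{sec:sym} then applies.

Say that $y$ \emph{sees} $B$ if $B\in\cB_g$ and $(g,y)\in F$. Each $y$ sees at most $q=4h^5$ clusters, and each cluster is seen by at most $2h^4$ vertices. Join two clusters in a graph $H$ if some $y$ sees both. This graph has maximum degree at most $R=8h^9$. Lemma~\ref{lem:gram} gives vectors $\zeta_B$ with error $(2R+3)/\kappa=O(h^{-4})$. In particular, the vectors $\zeta_g=\sum_{B\in\cB_g}\alpha_B\zeta_B$ have norm $O(1)$.

Fix $y$, and put $c_B=\sigma_{gy}\alpha_B$ for each cluster $B\in\cB_g$ that $y$ sees. Then $\sum_B|c_B|\le4\deg_F(y)$. By Lemmas~\ref{lem:probe} and~\ref{lem:gram},
\[
\Big(\sum_Bc_BK(y,B)\Big)^2\le\Big\|\sum_g\sigma_{gy}\zeta_g\Big\|^2+O\big(h^{-4}\deg_F(y)^2\big).
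\]
Take square roots, sum over $y$, and apply~\eqref{eq:groth}.
\end{proof}

\section{Bounding Randomly Signed Sums}\label{sec:signs}

In this section, we prove Theorem~\ref{thm:signs}. We first treat graphs of the following form.

\begin{definition}
A \emph{star system} is a nonempty family $\cG$ of edge-disjoint stars such that:
\begin{enumerate}
\item each star $g$ has a center $u_g$ and a set $N_g$ of exactly $s$ leaves;
\item each vertex is a leaf of at most $\Delta$ stars;
\item at most $8s|\cG|/\Delta$ vertices occur as leaves.
\end{enumerate}
Different stars may share a center, and the center of one star may be a leaf of another.
\end{definition}

\begin{lemma}\label{lem:stars}
If the edges of a star system $\cG$ receive independent uniform signs $\sigma_{gv}$, then
\[
\E\Big\|\sum_{g\in\cG}\sum_{v\in N_g}\sigma_{gv}\tau_{u_gv}\Big\|\le Ch^{-1/2}\cdot s|\cG| .
\]
\end{lemma}

\subsection{Removing the Centers}

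For distinct $x,y,z$, let $\gamma_{xyz}=\frac12(\tau_{yx}\tau_{yz}+\tau_{yz}\tau_{yx})$. This is the average of the two $3$-cycles on $\{x,y,z\}$, so it is self-adjoint and symmetric in $x,y,z$. Define
\[
X_g=\frac1s\sum_{v\in N_g}\sigma_{gv}\tau_{u_gv},\qquad
\Theta_g=\frac1{s^3}\sum_{\substack{x,y,z\in N_g\\ \text{distinct}}}\sigma_{gy}\sigma_{gz}\gamma_{xyz}.
\]

\begin{claim}\label{clm:center}
In every state, $\ex{X_g}^4\le2\ex{\Theta_g}+4/s$.
\end{claim}

\begin{proof}
Drop the index $g$. For $v\in N$, let $M_v=\frac1s\sum_{z\in N\setminus\{v\}}\sigma_z\tau_{vz}$. By~\eqref{eq:conj}, $\tau_{uv}X=M_v\tau_{uv}+\sigma_v/s$. Since $M_v$ is self-adjoint and $\tau_{uv}$ is unitary,
\[
\ex X^2\le\ex{X^2}=\frac1s\sum_v\sigma_v\ex{\tau_{uv}X}\le\frac1s\sum_v\|M_v\psi\|+\frac1s .
\]
Squaring gives $\ex X^4\le\frac2s\sum_v\ex{M_v^2}+2/s^2$. Expanding the squares gives $\frac1s\sum_vM_v^2=\Theta+(s-1)/s^2$.
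\end{proof}

\subsection{Sampling Disjoint Clusters}

\begin{claim}\label{clm:sample}
We have $\E\big\|\sum_g\Theta_g\big\|\le Ch^{-2}|\cG|$.
\end{claim}

\begin{proof}
Give each leaf vertex one random role, independently of the other vertices and of the signs. With probability $\Delta/s$ it is a \emph{probe}. For each star $g$ of which it is a leaf, with probability $k/s$ it is \emph{assigned to $g$}. Otherwise it is idle. This is well defined, because $\Delta/s+\Delta k/s\le1$.

Let $Y$ be the set of probes, and let $A_g$ be the set of vertices assigned to $g$. These sets are pairwise disjoint, and $\E|Y|\le8|\cG|$. Put
\[
\widetilde\Theta_g=\frac1{\Delta k^2}\sum_{y\in Y\cap N_g}\sigma_{gy}\sum_{\substack{x,z\in A_g\\x\ne z}}\sigma_{gz}\gamma_{xyz}.
\]
Each triple of distinct leaves appears here with probability $\Delta k^2/s^3$. So the average of $\widetilde\Theta_g$ over the roles is $\Theta_g$. By convexity, it suffices to bound $\E\|\sum_g\widetilde\Theta_g\|$, where the expectation is over both signs and roles.

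Call $g$ \emph{bad} if $|Y\cap N_g|>2\Delta$ or $|A_g|>2k$. Condition on the event that a given triple appears in $\widetilde\Theta_g$. The number of other probes in $N_g$ has mean and variance at most $\Delta$. The number of other vertices in $A_g$ has mean and variance at most $k$. By Chebyshev's inequality, $g$ is bad with conditional probability at most $1/\Delta+k/(k-1)^2\le5/\Delta$. Summing over triples, the bad stars contribute at most $5|\cG|/\Delta$ to the expected norm.

Let $F$ consist of the pairs $(g,y)$ with $g$ not bad and $y\in Y\cap N_g$. It depends only on the roles. It has maximum degree at most $2\Delta$, so $|F|\le2\Delta|\cG|$. Split $A_g$ into $A_g^+$ and $A_g^-$ according to the sign $\sigma_{gz}$. Terms with $x$ and $z$ in different parts cancel in pairs, and therefore
\[
\sum_{\substack{x,z\in A_g\\x\ne z}}\sigma_{gz}\gamma_{xyz}=J_{y,A_g^+}^2-J_{y,A_g^-}^2-|A_g^+|+|A_g^-| .
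\]
Lemma~\ref{lem:key} is deterministic, so we may apply it to each of the families $(A_g^+)$ and $(A_g^-)$, indexed by the stars that are not bad. This gives
\[
\Big\|\sum_{g\text{ not bad}}\widetilde\Theta_g\Big\|\le\frac C\Delta\big\|\sigma|_F\big\|_{\infty\to1}+Ch^{-2}|\cG| .
\]
Given the roles, $\|\sigma|_F\|_{\infty\to1}$ is the maximum of at most $2^{|\cG|+|Y|}$ sums, each of $|F|$ independent signs. Its conditional expectation is therefore at most $\sqrt{2|F|(|\cG|+|Y|)}$. Averaging over the roles gives at most $6\sqrt\Delta\,|\cG|$. Since $\sqrt\Delta=h^2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stars}]
By Claim~\ref{clm:center} and the convexity of the fourth power,
\[
\Big\|\frac1{|\cG|}\sum_gX_g\Big\|^4\le\frac2{|\cG|}\Big\|\sum_g\Theta_g\Big\|+\frac4s .
\]
By Claim~\ref{clm:sample}, the right side has expectation $O(h^{-2})$. Take fourth roots and use Jensen's inequality.
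\end{proof}

\subsection{Concluding the Theorem}

\begin{claim}\label{clm:find}
Every simple graph with $n$ vertices and at least $8sn$ edges contains a star system.
\end{claim}

\begin{proof}
Let $U$ be a minimal nonempty vertex set that spans at least $8s|U|$ edges. By minimality, every $U'\subseteq U$ meets at least $8s|U'|$ of these edges. By Hall's theorem, we can give each $v\in U$ exactly $8s$ incident edges inside $U$, with no edge given out twice. Orient these edges away from $v$.

Mark each vertex of $U$ independently with probability $p=\Delta/(16s)$. Keep an arc $v\to u$ if $u$ is marked and $v$ has at most $\Delta$ marked out-neighbors. Given that $u$ is marked, the expected number of other marked out-neighbors of $v$ is at most $\Delta/2$. By Markov's inequality, each arc is kept with probability at least $p/2$. So at least $\Delta|U|/4$ arcs are kept in expectation.

At each marked vertex, group the kept incoming arcs into stars with $s$ leaves, discarding fewer than $s$ arcs. In expectation we discard at most $sp|U|=\Delta|U|/16$ arcs. Hence some outcome yields a family $\cG$ of stars with $s|\cG|\ge\Delta|U|/8$. This is a star system.
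\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signs}]
Choose $h=O(\eta^{-2})$ large enough that the factor $Ch^{-1/2}$ in Lemma~\ref{lem:stars} is at most $\eta$. Using Claim~\ref{clm:find}, remove star systems until fewer than $8sn=O(n/\eta^{36})$ edges remain. Apply Lemma~\ref{lem:stars} to each system, and bound each remaining edge by $1$.
\end{proof}

We will need the estimate for parallel edges and continuous coefficients.

\begin{corollary}\label{cor:multi}
Let $(V,E)$ be a loopless multigraph with $n$ vertices and $m$ edges, and let $x$ be uniform in $[-1,1]^E$. For every $\eta\in(0,1)$,
\[
\E\Big\|\sum_ex_e\tau_e\Big\|\le\eta m+O(n/\eta^{38}).
\]
\end{corollary}

\begin{proof}
Given $x$, choose independent signs $\sigma_e$ with means $x_e$. Unconditionally, these are independent uniform signs, and by Jensen's inequality it suffices to bound $\E\|\sum_e\sigma_e\tau_e\|$. A pair of multiplicity $\mu\ge\eta^{-2}$ contributes at most $\sqrt\mu\le\eta\mu$. The other edges split into at most $\eta^{-2}$ simple graphs, and we apply Theorem~\ref{thm:signs} to each.
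\end{proof}

\section{Building the Sparsifier}\label{sec:build}

Let $G=(V,E,w)$ have $m>n$ edges, all of positive weight. Define
\[
\cP=\Big\{(w_e\delta_e)_{e\in E}:\ \delta\text{ is an energy profile with }\sum_ew_e\delta_e\le1\Big\}.
\]
By Claim~\ref{clm:profiles}, this set is convex and contains $0$. The main work of this section is to prove the following lemma.

\begin{lemma}\label{lem:cover}
Let $\xi=(n/m)^{1/40}$. Then $\cP$ is covered by $C^m$ translates of $C\xi B_1$.
\end{lemma}

\subsection{Recording the Scales}

Let $\delta$ be a profile with $\sum_ew_e\delta_e\le1$. For each edge $e$, let $a_e$ be the smallest number of the form $2^j/m$, with $j\ge0$ an integer, such that $w_e\delta_e\le a_e$. We call $a=(a_e)$ the \emph{type} of $\delta$. Since $a_e\le1/m+2w_e\delta_e$, the positive integers $ma_e$ sum to at most $3m$. So there are at most $\binom{3m}{m}\le8^m$ types. From now on, fix one type.

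Set
\[
M=\log_2(2/\xi),\qquad\eta=\xi/M,\qquad T=4+\lceil\log_2(1/\eta)\rceil=O(M).
\]
An edge is \emph{heavy} if $a_e>M/m$, and \emph{light} otherwise. At most $3m/M$ edges are heavy. The \emph{level} of a light edge is the least integer $i$ with $a_e/w_e\le4^i$. For a light edge of level $i$ and every profile of our type,
\begin{equation}\label{eq:level}
\sqrt{\delta_e}\le2^i,\qquad w_e4^i\le4M/m .
\end{equation}

\subsection{Contracting Between Scales}

\begin{claim}\label{clm:contract}
We can assign to each light edge $e$ a pair $\bar e$ of vertices, possibly a loop, depending only on the type, so that:
\begin{enumerate}
\item $|\sqrt{\delta_e}-\sqrt{\delta_{\bar e}}|\le\eta2^i$ for every profile $\delta$ of this type and every light edge $e$ of level $i$;
\item $\sum_in_i\le2Tn$, where $n_i$ is the number of vertices that occur in a non-loop pair $\bar e$ with $e$ of level $i$.
\end{enumerate}
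\end{claim}

\begin{proof}
We treat each residue class of levels modulo $T$ separately, in increasing order. We maintain a map $\rho:V\to V$, initially the identity. The invariant is that, on reaching level $i$, every vertex $v$ and every profile of our type satisfy
\[
\sqrt{\delta_{v\rho(v)}}\le2^{i+1-T}.
\]
For an edge $e=\{u,v\}$ of level $i$, put $\bar e=\{\rho(u),\rho(v)\}$. Two applications of Claim~\ref{clm:profiles} give
\[
|\sqrt{\delta_e}-\sqrt{\delta_{\bar e}}|\le2^{i+3-T}\le\eta2^i .
\]

The non-loop pairs of level $i$ form a graph on $n_i$ vertices with no isolated vertex. An inclusion-minimal edge cover of this graph is a spanning forest of stars, each with at least two vertices. Compose $\rho$ with the map that sends each of these stars to its center. The image of $\rho$ loses at least $n_i/2$ vertices.

If this step moves the image of $v$ from $\rho(v)$ to $z$, then $\{\rho(v),z\}=\bar e$ for some $e$ of level $i$. By~\eqref{eq:level} and Claim~\ref{clm:profiles},
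\[
\sqrt{\delta_{vz}}\le\sqrt{\delta_{\bar e}}+2\sqrt{\delta_{v\rho(v)}}\le2^i+2^{i+3-T}+2^{i+2-T}\le2^{i+1}.
\]
This is the invariant at level $i+T$. The image of $\rho$ starts with $n$ vertices, so the $n_i$ in one residue class sum to at most $2n$.
\end{proof}

\subsection{Bounding the Size of the Cover}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $E'$ be the set of light edges for which $\bar e$ is not a loop. For a profile $\delta$ of our type and $e\in E'$ of level $i$, define
\[
y_e(\delta)=\exp(-\delta_{\bar e}/4^i).
\]
Let $\cY\subseteq[0,1]^{E'}$ be the set of all resulting vectors. By Claim~\ref{clm:profiles}, for each $\delta$ and each level $i$, there is one state with $y_e(\delta)=\ex{\tau_{\bar e}}$ for all $e\in E'$ of that level. Hence
\[
\sup_{y\in\cY}|\langle x,y\rangle|\le\sum_i\Big\|\sum_{e\in E'\text{ of level }i}x_e\tau_{\bar e}\Big\|\qquad\text{for all }x\in\R^{E'} .
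\]
Let $x$ be uniform in $[-1,1]^{E'}$. By Corollary~\ref{cor:multi} and Claim~\ref{clm:contract}, the right side has expectation at most $r/2$, where
\[
r=2\eta m+CTn\eta^{-38}.
\]
By Markov's inequality, $Q(\cY,r)$ contains at least half of the cube, so its volume is at least $1$. By Lemma~\ref{lem:dual}, we can split $\cY$ into $C^m$ parts of $\ell_1$-diameter at most $2r$. (If $E'$ is empty, one part suffices.) Since $n/m=\xi^{40}$,
\begin{equation}\label{eq:r}
Mr/m\le2\xi+CM^{40}\xi^2=O(\xi).
\end{equation}

For each heavy edge, split $[0,a_e]$ into $\lceil1/\xi\rceil\le2^M$ intervals of length at most $\xi a_e$. There are at most $2^{3m}$ ways to choose one interval for each heavy edge.

Now let $\delta$ and $\delta'$ be profiles of our type that agree on the part of $\cY$ and on all of these intervals. The heavy edges contribute at most $3\xi$ to $\sum_ew_e|\delta_e-\delta'_e|$. For a light edge of level $i$, Claim~\ref{clm:contract} and~\eqref{eq:level} give
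\[
\delta_{\bar e}\le4\cdot4^i,\qquad|\delta_e-\delta_{\bar e}|\le3\eta4^i,
\]
and the same holds for $\delta'$. If $\bar e$ is a loop, then $\delta_{\bar e}=\delta'_{\bar e}=0$. Otherwise $|\delta_{\bar e}-\delta'_{\bar e}|\le C4^i|y_e(\delta)-y_e(\delta')|$, because the logarithm is Lipschitz on $[\exp(-4),1]$. By~\eqref{eq:level} and~\eqref{eq:r}, the light edges contribute at most
\[
\frac{4M}m\,(6\eta m+Cr)=O(\xi).
\]
Taking all types together, we have covered $\cP$ by $C^m$ sets of $\ell_1$-diameter $O(\xi)$.
\end{proof}

\subsection{Putting It Together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $w$ has $m>n$ positive entries, and let $\xi=(n/m)^{1/40}$. By Lemmas~\ref{lem:cover} and~\ref{lem:dual}, the symmetric convex body $Q(\cP,C\xi)$ has volume at least $c^m$. By Theorem~\ref{thm:partial}, there is $x\in[-1,1]^E$ with at least $m/2$ entries equal to $\pm1$ such that
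\[
|\langle x,p\rangle|\le C_1\xi\qquad\text{for all }p\in\cP,
\]
where $C_1$ is an absolute constant. Replacing $x$ by $-x$ if necessary, at least $m/4$ of its entries equal $-1$.

Put $w'_e=(1+x_e)w_e$. These weights are nonnegative, and at most $3m/4$ of them are positive. For a state with $\ex{\cL_w}>0$, the vector $p_e=w_e(1-\ex{\tau_e})/\ex{\cL_w}$ lies in $\cP$. If $\ex{\cL_w}=0$, then every term vanishes and $\ex{\cL_{w'}}=0$. Hence
\[
(1-C_1\xi)\cL_w\preceq\cL_{w'}\preceq(1+C_1\xi)\cL_w .
\]

Repeat this step as long as more than $C_2n/\eps^{40}$ weights are positive, where $C_2$ is a large absolute constant. The number of edges shrinks by a factor of at least $4/3$ in each step. So the errors sum to at most
\[
C_1C_2^{-1/40}\,\eps\sum_{j\ge0}(3/4)^{j/40}\le\eps/2 .
\]
The products of the lower and upper factors are then at least $1-\eps/2$ and at most $\exp(\eps/2)\le1+\eps$, respectively. The final weights form a $(1\pm\eps)$ interchange sparsifier of size at most $C_2n/\eps^{40}$.
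\end{proof}

\end{document}
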